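\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\C{\mathbb{C}}
\def\cR{\mathcal{R}}
\def\one{\mathbf{1}}
\newcommand{\fe}{\mathrm{e}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\mean}[1]{[#1]}

\begin{document}

\title[Polynomial growth of Sobolev norms]{A polynomial lower bound for the growth of
Sobolev norms in the cubic nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}\noindent
The $H^s$-norms of solutions of the defocusing cubic nonlinear Schr\"odinger equation on $\T^2$
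grow at most polynomially, uniformly on bounded sets of data. The known examples of growth
from small data come with an exponential bound on the time.

In this paper we prove that polynomial time is enough. For every $s>1$, $0<\delta\le1$ and
$K\ge2$, and for either sign of the nonlinearity, there is a solution with
$$
\|u(0)\|_{H^s}\le\delta,\qquad \|u(T)\|_{H^s}\ge K,\qquad T\le (K/\delta)^{C(s)} .
$$
Hence no subpolynomial bound can hold uniformly on a ball of $H^s$, however small.
On $\R\times\T^2$ we obtain a single solution whose norm exceeds a power of $\log t$ along a
sequence of times.

The proof separates the low and the high frequencies. The high frequency component obeys an
almost linear equation whose coefficients are given by the low frequency component, and we
choose the latter so that this equation transports mass to higher frequencies.
\end{abstract}

\section{Introduction}

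We study the long time behavior of the cubic nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{model}
\left\{\begin{aligned}
&i\partial_tu+\Delta u=\lambda|u|^2u &&\mbox{for}\,\,\, x\in\T^2\,\,\,\mbox{and}\,\,\, t>0,\\
&u(0,x)=u^0(x) &&\mbox{for}\,\,\, x\in\T^2,
\end{aligned}\right.
\end{equation}
where $\T=\R/2\pi\Z$ and $u^0\in H^s(\T^2)$ with $s>1$. The equation is defocusing for
$\lambda=1$ and focusing for $\lambda=-1$. It has a unique local solution, which continues as
long as its $H^s$-norm stays bounded. The solution is global if $\lambda=1$ or if $u^0$ is
small; see \cite{Bo93}.

The mass
$$
M_0\triangleq\frac1{(2\pi)^2}\int_{\T^2}|u(t,x)|^2\,dx
$$
and the energy are conserved. They control the $H^1$-norm of small solutions, but no higher
norm. The possible transfer of energy to high frequencies is measured by
$$
\mathcal G_{s,\delta}(T)\triangleq
\sup\big\{\|u(t)\|_{H^s}:\ \|u^0\|_{H^s}\le\delta,\ 0\le t\le T\big\}.
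$$

For $\lambda=1$, Bourgain \cite{Bo96} and Staffilani \cite{St} proved polynomial upper bounds,
which have the form
\begin{equation}\label{upper}
\mathcal G_{s,\delta}(T)\le C(s,\delta)\,(1+T)^{\alpha(s)};
\end{equation}
see \cite{So,PTV} for improvements of the exponent. Bourgain \cite{Bo00} asked whether unbounded
solutions exist, and conjectured that their growth is slower than every power of $t$.

In the other direction, Kuksin \cite{Ku} obtained growth for large data. Colliander, Keel,
Staffilani, Takaoka and Tao \cite{CKSTT} proved that there are solutions going from size $\delta$
to size $K$, for any $\delta$ and $K$. Guardia and Kaloshin \cite{GK} obtained growth by a factor
$K$ in time $K^c$, but without control of the initial $H^s$-norm. When this norm is required to be
at most $\delta$, the time bound is $\exp((K/\delta)^c)$; see \cite{GK} with its erratum, and
Guardia, Haus and Procesi \cite{GHP}. This gives
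\begin{equation}\label{lower-old}
\mathcal G_{s,\delta}(T)\gtrsim(\log T)^{c}.
\end{equation}
Related instabilities are found in \cite{Ha,GHHMP,GG}. To our knowledge, \eqref{lower-old} is the
best lower bound available, and it has been open whether $\mathcal G_{s,\delta}$ grows
polynomially or subpolynomially.

\subsection{Our main result}

Our starting point is an observation made by Wu \cite{Wu} in the design of a splitting method for
the cubic NLS equation on $\T$. Up to smoother terms, the low frequency component of a solution
evolves by itself. The high frequency component solves a linear equation, in which the rest of the
solution appears only through a phase proportional to $M_0$. The two components can therefore be
tracked separately.

We make the same separation on $\T^2$. The linear equation for the high frequency component
now has further terms. Two low modes $k,l$ couple two high modes $x',x$ whenever the four points
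form a rectangle. Schematically,
\begin{equation}\label{scheme}
i\partial_t \hat u_x\approx(|x|^2+2\lambda M_0)\hat u_x
+2\lambda\sum_{\rm rectangles}\hat u_k\,\overline{\hat u_l}\;\hat u_{x'} .
\end{equation}
For any two lattice points $x',x$ there are lattice points $k,l$ that complete such a rectangle.
We can thus prescribe the matrix in \eqref{scheme} by choosing the low frequency component, and we
make it a discrete transport operator. Each step adds the same amount to $|x|^2$. After $J$ steps
the square of the $H^s$-norm is proportional to $J^s$, while the low modes contribute only a
multiple of $J$.

This leads to the following theorem.

\begin{theorem}\label{the:main}
Let $s>1$ and $\lambda=\pm1$. There is a constant $C=C(s)$ with the following property. For any
$0<\delta\le1$ and $K\ge2$, there exist a trigonometric polynomial $u^0$ and a time
$0<T\le(K/\delta)^{C}$ such that the solution of \eqref{model} exists on $[0,T]$ and
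$$
\|u^0\|_{H^s}\le\delta,\qquad\|u(T)\|_{H^s}\ge K .
$$
In particular,
\begin{equation}\label{lower-new}
\mathcal G_{s,\delta}(T)\ge\delta\,T^{1/C}\qquad\mbox{for all}\,\,\,T\ge(2/\delta)^{C}.
\end{equation}
\end{theorem}

\begin{remark}
{\upshape
(1) By \eqref{lower-new}, the estimate \eqref{upper} fails for $\alpha(s)<1/C$. So Bourgain's
subpolynomial bound is false if its constant is required to be uniform on a ball of $H^s$.

(2) The theorem holds on $\T^d$ for every $d\ge2$, by taking solutions that depend on two
variables.

(3) Three features make the time polynomial. First, the set of frequencies has polynomial size
(Lemma \ref{lem:set}). Second, each step of the transport is shared among many weak rectangles.
Their effects add coherently, so the transport ends before the instabilities of the individual
modes develop (Lemma \ref{lem:leak}). Third, the reaction of the low modes on the high modes
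cancels to leading order (Lemma \ref{lem:stab}). This cancellation is what allows every $s>1$.
}
\end{remark}

\subsection{Further discussions}

\begin{itemize}
\item {\bf A single unbounded solution on $\R\times\T^2$.}
Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} constructed solutions on this space whose norms
grow like $\exp(c\sqrt{\log\log t})$ along a sequence of times. Inserting our construction into
their modified scattering theorem improves the rate.
\end{itemize}

\begin{theorem}\label{the:wave}
Let $s\ge30$ be an integer. There exist $c>0$, a solution $U\in C([1,\infty);H^s(\R\times\T^2))$
of $i\partial_tU+\Delta U=|U|^2U$, and times $t_k\to\infty$ such that
$\|U(t_k)\|_{H^s}\ge(\log t_k)^c$.
\end{theorem}

\begin{itemize}
\item {\bf What is not proved.}
The data in Theorem \ref{the:main} depend on $K$. We do not construct a single unbounded solution
on $\T^2$, and we do not disprove Bourgain's conjecture for individual solutions. Our exponent
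$1/C$ is far below the exponents known in \eqref{upper}.

\item {\bf Related ideas.}
The reduction to a finite set of frequencies closed under completion of rectangles comes from
\cite{CKSTT}. Property (iv) in Lemma \ref{lem:set} is a variant of the no spreading condition of
\cite{GK}. Growth driven by an effective linear equation appears in \cite{Bo99} for time dependent
potentials and in \cite{MM} for a quasilinear equation. A Burgers approximation was used for the
toy model of \cite{CKSTT} in \cite{CMOS}. Designing mode interactions to perform a prescribed task
is in the spirit of \cite{Tao}. We do not use the toy model of \cite{CKSTT} or its heteroclinic
orbits.
\end{itemize}

\subsection{Organization}
Section \ref{sec:tool} contains the notation, a normal form lemma and a geometric lemma. The
approximate solution is built in Section \ref{sec:construction}. In Section \ref{sec:framework} we
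state the main proposition and deduce both theorems from it. The error estimates are proved in
Section \ref{sec:errors}, and the proposition in Section \ref{sec:bootstrap}.

\section{Notation and technical tools}\label{sec:tool}

\subsection{Notation}
We fix $s>1$. The notation $X\lesssim Y$ or $X=O(Y)$ means $|X|\le CY$ with $C$ depending only on
$s$, and $X\sim Y$ means $X\lesssim Y\lesssim X$. For $z\in\R^2$, we let $z^\perp$ be its rotation
by $\pi/2$ and $\av z=(1+|z|^2)^{1/2}$. We put
$$
\|a\|_{h^s}^2=\sum_{n\in\Z^2}\av n^{2s}|a_n|^2,\qquad
\|a\|_{\dot h^s}^2=\sum_{n\in\Z^2}|n|^{2s}|a_n|^2,\qquad
\|u\|_{H^s}=\|\hat u\|_{h^s},
$$
where $u=\sum\hat u_n\fe^{in\cdot x}$. The space $h^s$ is an algebra under convolution. Splitting
the sum at $\av n^s=\|a\|_{h^s}/\|a\|_{\ell^2}$ gives
\begin{equation}\label{interp}
\|a\|_{\ell^1}\lesssim\|a\|_{\ell^2}^{1-1/s}\|a\|_{h^s}^{1/s}.
\end{equation}

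Let $\Gamma_n$ be the set of triples $(n_1,n_2,n_3)$ in $\Z^2$ with $n_1-n_2+n_3=n$ and
$n_1,n_3\ne n$. On $\Gamma_n$ the phase function is
$$
\Omega=|n_1|^2-|n_2|^2+|n_3|^2-|n|^2=-2(n_1-n)\cdot(n_3-n).
$$
It vanishes exactly when $n_1,n_2,n_3,n$ are the consecutive vertices of a nondegenerate
rectangle. The resonant nonlinearity is
$$
\cR(a)_n\triangleq-|a_n|^2a_n+\sum_{\Gamma_n,\ \Omega=0}a_{n_1}\bar a_{n_2}a_{n_3}.
$$

\subsection{A normal form lemma}
As in \cite{Wu}, we remove the phase generated by the mass and integrate by parts once in time.
Let $N\ge1$ be an integer and $A>0$. If $\hat u^0$ is supported in $N\Z^2$, then so is $\hat u(t)$,
by uniqueness. We define $a$ by
\begin{equation}\label{def-a}
\hat u_{Nn}(t)=A\,\fe^{-i(N^2|n|^2+2\lambda M_0)t}\,a_n(\tau),\qquad\tau=A^2t.
\end{equation}

\begin{lemma}\label{lem:nf}
Suppose that $\|a(\tau)\|_{h^s}\le B$ on $[0,\tau_1]$ and that $\omega\triangleq N^2/A^2\ge B^2$.
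Then there is $c\in C^1([0,\tau_1];h^s)$ with $c(0)=a(0)$ and
$$
\|c-a\|_{h^s}\lesssim B^3/\omega,\qquad
\|i\partial_\tau c-\lambda\cR(c)\|_{h^s}\lesssim B^5/\omega .
$$
\end{lemma}

\begin{proof}
By \eqref{model},
$$
i\partial_\tau a_n=\lambda\cR(a)_n
+\lambda\sum_{\Gamma_n,\ \Omega\ne0}\fe^{-i\omega\Omega\tau}a_{n_1}\bar a_{n_2}a_{n_3}.
$$
Hence $a\in C^1([0,\tau_1];h^s)$ and $\|\partial_\tau a\|_{h^s}\lesssim B^3$. Put
$$
\mathcal N_n(\tau)=\lambda\sum_{\Gamma_n,\ \Omega\ne0}
\frac{\fe^{-i\omega\Omega\tau}}{\omega\Omega}\,a_{n_1}\bar a_{n_2}a_{n_3},
\qquad c(\tau)=a(\tau)-\mathcal N(\tau)+\mathcal N(0).
$$
Since $\Omega$ is an integer, $\|\mathcal N\|_{h^s}\lesssim B^3/\omega$. Moreover,
$$
i\partial_\tau c_n=\lambda\cR(a)_n-i\lambda\sum_{\Gamma_n,\ \Omega\ne0}
\frac{\fe^{-i\omega\Omega\tau}}{\omega\Omega}\,\partial_\tau(a_{n_1}\bar a_{n_2}a_{n_3}).
$$
The last sum and $\cR(a)-\cR(c)$ are both $O(B^5/\omega)$ in $h^s$.
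\end{proof}

\subsection{A geometric lemma}
Let $2\le J\le r$ be integers. Consider the graph whose vertices are $v=(j,\mu)$ with
$1\le j\le J$ and $1\le\mu\le r$. We call $j$ the layer of $v$. The edges are all the pairs
$e=(v',v)$ with $v'$ in a layer $j-1$ and $v$ in the layer $j$.

To each vertex we attach a frequency $x_v$, called a \emph{hub}. To each edge we attach two
frequencies $k_e$ and $l_e$, called a \emph{donor} and a \emph{receiver}.

\begin{lemma}\label{lem:set}
Let $r$ be larger than an absolute constant, and let $D=r^{100}$. There are pairwise distinct
points $x_v,k_e,l_e\in\Z^2$, forming a set $\Lambda$, with the following properties.
\begin{itemize}
\item[(i)] For $e=(v',v)$, the points $x_{v'},x_v,k_e,l_e$ are the consecutive vertices of a
rectangle $R_e$.
\item[(ii)] $|x_v|\sim D\sqrt j$ for $v$ in the layer $j$, $|k_e|\le2D$, and $\av{l_e}\le D/r$.
\item[(iii)] Any three points of $\Lambda$ that form a right triangle are vertices of one $R_e$.
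\item[(iv)] For every $z\in\R^2\setminus\Lambda$, at most $10^3$ pairs $\{X,X'\}\subset\Lambda$
satisfy $(X-z)\cdot(X'-z)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf Step 1: A random choice.}
Let $z_1=(1,0)$ and $z_j=z_{j-1}+z_{j-1}^\perp/|z_{j-1}|$. This is the spiral of Theodorus, and
\begin{equation}\label{spiral}
|z_j|^2=j,\qquad|z_j-z_{j-1}|=1,\qquad z_{j-1}+\sqrt{j-1}\,(z_j-z_{j-1})^\perp=0 .
\end{equation}
Put $H=r^{20}$, so that $D=H^5$. We choose the following parameters independently and uniformly.
For $v$ in the layer $j$, each coordinate of $x_v$ is an element of $H^2\Z$ within distance $H^3$
of the same coordinate of $Dz_j$. For an edge $e=(v',v)$ ending in the layer $j$, the number $t_e$
is an element of $H^{-2}\Z$ within distance $H^{-1}$ of $\sqrt{j-1}$. Define
$$
d_e=x_v-x_{v'},\qquad k_e=x_v+t_ed_e^\perp,\qquad l_e=x_{v'}+t_ed_e^\perp .
$$
These points lie in $\Z^2$. Since $d_e\ne0$ and $t_e\ne0$, (i) holds. By \eqref{spiral},
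$|l_e|\lesssim H^3\sqrt J+D/H\lesssim D/H$. As $k_e=l_e+d_e$, (ii) holds too.

Each parameter takes at least $H$ values. By the Schwartz--Zippel lemma \cite{Sch}, a nonzero
polynomial of degree $d$ in some of the parameters vanishes with probability at most $d/H$. There
are at most $3r^3$ points. Below we discard $O(r^{18})$ events, each of probability $O(H^{-1})$.
Some choice therefore avoids all of them.

We label the points by $\alpha$ and write $X_\alpha=x_{v(\alpha)}+Y_\alpha$. For a hub,
$Y_\alpha=0$ and we set $e(\alpha)=\emptyset$. Otherwise $v(\alpha)$ is an endpoint of an edge
$e=e(\alpha)$ and $Y_\alpha=t_ed_e^\perp$. A label is determined by $(v(\alpha),e(\alpha))$. Thus
$|X_\alpha-X_\beta|^2$ is a nonzero polynomial for $\alpha\ne\beta$, and we discard the event that
it vanishes.

{\bf Step 2: Right triangles.}
Let $\alpha,\beta,\gamma$ be distinct, and suppose that the polynomial
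$Q=(X_\alpha-X_\beta)\cdot(X_\gamma-X_\beta)$ is identically zero. We show that the three points
are vertices of one $R_e$. Discarding the zeros of all the other polynomials $Q$ then gives (iii).

Setting every $t_e=0$ shows that $v(\beta)$ equals $v(\alpha)$ or $v(\gamma)$. By symmetry, assume
$v(\alpha)=v(\beta)=v$. Then $e(\alpha)\ne e(\beta)$. The parts of $Q$ of degree two and one in the
variables $t_e$ give
$$
(Y_\alpha-Y_\beta)\cdot(Y_\gamma-Y_\beta)\equiv0,\qquad
(Y_\alpha-Y_\beta)\cdot(x_{v(\gamma)}-x_v)\equiv0 .
$$
In the first identity, specialize the hubs to distinct points of a line. If $e(\gamma)\ne e(\beta)$,
the left side becomes a product of two nonzero linear forms in the $t_e$, which is impossible. So
$e(\gamma)=e(\beta)$, and hence $v(\gamma)\ne v$.

By the second identity, each edge $e$ among $e(\alpha),e(\beta)$ has $d_e$ identically parallel to
$x_{v(\gamma)}-x_v$. Such an edge joins $v$ and $v(\gamma)$. At least one of $e(\alpha),e(\beta)$
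is an edge, and all three points are vertices of its rectangle.

{\bf Step 3: Concurrent lines.}
If $\alpha$ is not a hub, let $\ell_\alpha=x_{v(\alpha)}+\R\,d_{e(\alpha)}^\perp$. For $e\ne e'$,
the polynomial $d_e\cdot d_{e'}^\perp$ is nonzero, and we discard the event that it vanishes. The
lines $\ell_\alpha$ are then pairwise distinct.

Consider labels $\alpha_1,\alpha_2,\alpha_3$ such that $v(\alpha_3)$ is not an endpoint of
$e(\alpha_1)$ or $e(\alpha_2)$. We discard the event that $\ell_{\alpha_1}\ne\ell_{\alpha_2}$ and
the three lines have a common point $z$. To estimate its probability, fix all the parameters except
$x=x_{v(\alpha_3)}$. This fixes $z$. The condition $z\in\ell_{\alpha_3}$ reads
$(z-x)\cdot(x'-x)=0$, where $x'$ is the other hub of $e(\alpha_3)$. It is a nontrivial quadratic
equation in $x$, so the probability is $O(H^{-1})$.

It follows that every $z\notin\Lambda$ lies on at most four lines $\ell_\alpha$. Indeed, two lines
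with the same $v(\alpha)$ meet only at a hub. Five lines through $z$ would thus have five distinct
vertices $v(\alpha)$, and would contain a triple of the above type.

{\bf Step 4: Concurrent circles.}
For a pair $\pi$ of labels, let $C_\pi$ be the circle having the two points as a diameter. Consider
pairs $\pi_1,\pi_2,\{\alpha,\beta\}$ of one of the following types.
\begin{itemize}
\item[(A)] $\alpha$ is not a hub, and the points of $\pi_1,\pi_2$ do not depend on $t_{e(\alpha)}$.
\item[(B)] $\alpha$ is a hub, and neither $X_\beta$ nor the points of $\pi_1,\pi_2$ depend on
$x_{v(\alpha)}$.
\end{itemize}
We discard the event that $C_{\pi_1}\ne C_{\pi_2}$ and some $z\in C_{\pi_1}\cap C_{\pi_2}$
satisfies
\begin{equation}\label{circ}
(X_\alpha-z)\cdot(X_\beta-z)=0,\qquad z\ne X_\beta,
\end{equation}
together with $z\notin\ell_\alpha$ in type (A).

Fix all the parameters except $t_{e(\alpha)}$ in type (A), or except $x_{v(\alpha)}$ in type (B).
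This leaves at most two possibilities for $z$. In type (B), \eqref{circ} is a nontrivial linear
equation. In type (A) with $e(\beta)=e(\alpha)$, it is quadratic with leading coefficient
$|d_{e(\alpha)}|^2\neq0$. In type (A) with $e(\beta)\ne e(\alpha)$, it is linear. It is trivial
only if $X_\beta-z$ is parallel to $d_{e(\alpha)}$ and orthogonal to $x_{v(\alpha)}-z$, which forces
$z\in\ell_\alpha$. So each of these events has probability $O(H^{-1})$.

Now let $z\notin\Lambda$, and let $S$ be the set of labels occurring in the pairs $\pi$ with
$z\in C_\pi$. We claim that $|S|\le44$, which implies (iv). Suppose that $|S|\ge45$.

By (iii), a circle $C_\pi$ contains at most four points of $\Lambda$. Indeed, any third point on it
makes $\pi$ a diagonal of some $R_e$, and a diagonal determines $e$ because it contains $k_e$ or
$l_e$. Hence $z$ lies on two distinct circles $C_{\pi_1}$ and $C_{\pi_2}$.

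Suppose first that $S$ contains at least $13$ labels that are not hubs. At most $8$ of them share
an edge with a point of $\pi_1$ or $\pi_2$, and at most $4$ satisfy $z\in\ell_\alpha$. A remaining
one gives a discarded event of type (A).

Otherwise, $S$ contains at least $33$ hubs and at most $12$ other labels. These other labels and
the points of $\pi_1,\pi_2$ depend on at most $24+8=32$ hubs. A remaining hub gives a discarded
event of type (B). This proves the claim.
\end{proof}

\section{Construction of the approximate solution}\label{sec:construction}

\subsection{The parameters}
Fix an integer $\kappa\ge5$ with $\kappa(s-1)\ge5$. For a large integer $\Theta$, put
\begin{equation}\label{param}
m=\Theta^{-3},\quad w=\Theta^\kappa,\quad J=3\Theta w,\quad r=w^{20},\quad
\sigma_*=\Theta w,\quad\tau_*=\frac{\sigma_*}{2\sqrt r}.
\end{equation}
Then $\Theta\le w^{1/5}$, $J\le r$, $\tau_*\le1$ and $J\le mw^s$. Let $\Lambda$ and $D$ be given by
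Lemma \ref{lem:set}. The high frequency component will be a packet on the hubs, of width about $w$
layers, and it will cross $2\Theta w$ layers. The low frequency component lives on the donors and
the receivers.

\subsection{Approximation}

{\bf Step 1: The equations on $\Lambda$.}
Suppose that
\begin{equation}\label{on-Lambda}
i\partial_\tau c_n=\lambda\cR(c\,1_\Lambda)_n+\widetilde F_n\qquad\mbox{for}\,\,\,n\in\Lambda .
\end{equation}
We write
\begin{equation}\label{bPq}
c_{x_v}=b_v,\qquad c_{k_e}=r^{-1/2}P_e,\qquad c_{l_e}=-i\lambda q_e,\qquad\sigma=2\sqrt r\,\tau,
\end{equation}
and denote $\partial_\sigma$ by a dot. By Lemma \ref{lem:set} (iii), the only rectangles in
$\Lambda$ are the $R_e$. Each is counted twice in $\cR$, and its diagonals are $\{x_{v'},k_e\}$ and
$\{x_v,l_e\}$. So \eqref{on-Lambda} becomes
\begin{equation}\label{full}
\begin{aligned}
\dot b_v&=\frac1r\sum_{e=(v',v)}\bar q_eP_eb_{v'}-\frac1r\sum_{e=(v,v'')}q_e\bar P_eb_{v''}
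+\frac{i\lambda}{2\sqrt r}|b_v|^2b_v+O(\|\widetilde F\|_{\ell^\infty}),\\
\dot P_e&=-q_eb_v\bar b_{v'}+\frac{i\lambda}{2r^{3/2}}|P_e|^2P_e+O(\|\widetilde F\|_{\ell^\infty}),\\
\dot q_e&=\frac1r\,b_{v'}P_e\bar b_v+\frac{i\lambda}{2\sqrt r}|q_e|^2q_e
+O(\|\widetilde F\|_{\ell^\infty}),
\end{aligned}
\end{equation}
where $e=(v',v)$ in the last two lines.

{\bf Step 2: Freezing the receivers.}
Since $r$ is large, we expect $q_e\approx1$. We collect the values in the layer $j$ into a vector
$b_j\in\C^r$. We collect the $P_e$ with $e=((j-1,\nu),(j,\mu))$ into a matrix $P_j=(P_{j,\mu\nu})$.
Matrices act by averages:
$$
(Pb)_\mu=\frac1r\sum_\nu P_{\mu\nu}b_\nu,\qquad
(P^*b)_\nu=\frac1r\sum_\mu\bar P_{\mu\nu}b_\mu,\qquad
(b\otimes b')_{\mu\nu}=b_\mu b'_\nu .
$$
With $b_0=b_{J+1}=0$, the first two equations of \eqref{full} take the form
\begin{equation}\label{chain}
\begin{aligned}
\dot b_j&=P_jb_{j-1}-P_{j+1}^*b_{j+1}+f_j &&\mbox{for}\,\,\,1\le j\le J,\\
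\dot P_j&=-b_j\otimes\bar b_{j-1}+g_j &&\mbox{for}\,\,\,2\le j\le J .
\end{aligned}
\end{equation}
Here $f$ and $g$ collect the remaining terms.

{\bf Step 3: A travelling profile.}
Let $\one=(1,\dots,1)\in\C^r$. We look for an approximate solution of \eqref{chain} of the form
$b_j=\beta_j\one$, $P_j=p_j\one\otimes\one$.

\begin{lemma}\label{lem:profile}
For large $\Theta$, there are smooth real functions $\beta_j,p_j$ $(j\in\Z)$ on $[0,\sigma_*]$ such
that
\begin{equation}\label{prof-eq}
\dot\beta_j=p_j\beta_{j-1}-p_{j+1}\beta_{j+1}+\varrho_j,\qquad
\dot p_j=-\beta_j\beta_{j-1},\qquad\|\varrho\|_{\ell^2}\lesssim w^{-3},
\end{equation}
and
\begin{equation}\label{prof-bd}
\begin{gathered}
|\beta_j|\lesssim m^{\frac12}w^{-\frac12},\qquad
|\beta_{j+1}-\beta_j|+|\dot\beta_j|\lesssim m^{\frac12}w^{-\frac32},\\
\tfrac12\le p_j\le2,\qquad|p_{j+1}-p_j|+|\dot p_j|\lesssim w^{-1}.
\end{gathered}
\end{equation}
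Moreover, $\sum_j\beta_j^2\sim m$, and $\beta_j(\sigma)=0$ unless $w+2\sigma\le j\le3w+2\sigma$.
\end{lemma}

\begin{proof}
Fix a real $\psi\in C_0^\infty((1,2))$ with $\int\psi^2=1$. Let
$$
\phi_0(\xi)=1+m\int_{-\infty}^\xi\psi^2,\qquad
Z(\theta,\xi)=\xi+2\theta\phi_0(\xi),\qquad0\le\theta\le\Theta .
$$
Since $m\Theta\le\Theta^{-2}$, the map $\xi\mapsto Z$ is a diffeomorphism of $\R$. The derivatives
of this map and of its inverse are bounded uniformly in $\theta$ and $\Theta$. Define
$\phi(\theta,y)$ and $\Psi(\theta,y)$ by
$$
\phi(\theta,Z)=\phi_0(\xi),\qquad
\Psi(\theta,Z)=\big(2m\phi_0(\xi)/\partial_\xi Z\big)^{1/2}\psi(\xi).
$$
Differentiating along the characteristics gives
\begin{equation}\label{burgers}
\phi_\theta=-2\phi\phi_y=-\Psi^2,\qquad\Psi_\theta+2\phi\Psi_y+\phi_y\Psi=0 .
\end{equation}
We have $1\le\phi\le1+m$. For $0\le k\le4$, we have $|\partial_y^k\Psi|\lesssim m^{1/2}$ and
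$|\partial_y^{k+1}\phi|\lesssim m$. The function $\Psi(\theta,\cdot)$ is supported in
$[1+2\theta,3+2\theta]$, and $\int\Psi^2dy=(1+m)^2-1$.

Let $\varepsilon=1/w$ and
$$
G(\theta,y)=\varepsilon^{-2}\int_0^\theta
\Big[\Psi(\theta',y)^2-\Psi(\theta',y+\tfrac\varepsilon2)\Psi(\theta',y-\tfrac\varepsilon2)\Big]d\theta' .
$$
By Taylor's formula, $|G|+|G_y|\lesssim m\Theta\le1$. We set
$$
\beta_j(\sigma)=\varepsilon^{1/2}\Psi(\varepsilon\sigma,\varepsilon j),\qquad
p_j(\sigma)=(\phi+\varepsilon^2G)\big(\varepsilon\sigma,\varepsilon(j-\tfrac12)\big).
$$
Then $\dot p_j=-\beta_j\beta_{j-1}$ holds exactly, and \eqref{prof-bd} follows from the bounds
above. Since the differences are centered,
$$
p_{j+1}\beta_{j+1}-p_j\beta_{j-1}
=\varepsilon^{3/2}\big(2\phi\Psi_y+\phi_y\Psi\big)(\varepsilon\sigma,\varepsilon j)+O(\varepsilon^{7/2}).
$$
So $\varrho_j=O(\varepsilon^{7/2})$ by \eqref{burgers}. At each time, only $O(w)$ of the
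$\varrho_j$ are nonzero, whence $\|\varrho\|_{\ell^2}\lesssim w^{-3}$. Finally,
$\sum\beta_j^2=\int\Psi^2dy+O(m\varepsilon)\sim m$.
\end{proof}

Note that $\beta_j$ vanishes on $[0,\sigma_*]$ for $j\le1$ and for $j\ge J$.

{\bf Step 4: The initial data.}
Let $a^0$ be the sequence supported in $\Lambda$ that corresponds under \eqref{bPq} to
\begin{equation}\label{data}
b_j=\beta_j(0)\one,\qquad P_j=p_j(0)\one\otimes\one,\qquad q_e=1 .
\end{equation}
Put $E_0=\|a^0\|_{h^s}$. We add the contributions of the hubs, the donors and the receivers. By
Lemma \ref{lem:set} (ii), Lemma \ref{lem:profile} and $J\le mw^s$,
\begin{equation}\label{E0}
1\le E_0^2\lesssim rD^{2s}w^sm+Jr^2\cdot r^{-1}D^{2s}+Jr^2(D/r)^{2s}\lesssim rD^{2s}w^sm .
\end{equation}
We fix $C_0=C_0(s)$ such that $\max\{E_0,r\}\le\Theta^{C_0}$ for all large $\Theta$.

\section{Framework of the proof}\label{sec:framework}

Let $\gamma=5+\frac{2s}{s-1}$. Both theorems follow from the next statement on approximate
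solutions of the resonant system.

\begin{proposition}\label{prop:main}
There are $\Theta_0,c_0>0$, depending only on $s$, such that the following holds for
$\Theta\ge\Theta_0$ and $B\ge\Theta^{C_0}$. Suppose that $c\in C^1([0,\tau_*];h^s)$ satisfies
\begin{equation}\label{hyp}
c(0)=a^0,\qquad\|c(\tau)\|_{h^s}\le B,\qquad
\|i\partial_\tau c-\lambda\cR(c)\|_{h^s}\le B^{-\gamma}.
\end{equation}
Then
\begin{equation}\label{growth}
\|c(\tau_*)\|_{\dot h^s}\ge c_0\,\Theta^{s/2}E_0 .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{the:main}]
Let $R=K/\delta\ge2$. Let $\Theta$ be the least integer with $\Theta\ge\Theta_0$ and
$c_0\Theta^{s/2}\ge2R$. With a large constant $C_1=C_1(s)$, put
$$
B=C_1R\,\Theta^{C_0},\qquad N=\lceil B^{\gamma+5}\rceil,\qquad A=\frac{\delta}{N^sE_0},\qquad
u^0(x)=A\sum_na_n^0\,\fe^{iNn\cdot x}.
$$
Then $\|u^0\|_{H^s}\le AN^sE_0=\delta$. Let $T_1=\tau_*/A^2$. The numbers $\Theta$, $B$, $N$, $E_0$
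and $\delta^{-1}$ are all bounded by powers of $R$. Hence $T_1\le R^{C}$ for some $C=C(s)$.

Suppose that $\|u(t)\|_{H^s}<K$ for all $t\le T_1$ in the interval of existence. Then $u$ exists on
$[0,T_1]$. Define $a$ by \eqref{def-a}. Our assumption and the conservation of mass give
$$
\|a(\tau)\|_{\dot h^s}<\frac K{AN^s}=RE_0,\qquad\|a(\tau)\|_{\ell^2}\le E_0
\qquad\mbox{for}\,\,\,0\le\tau\le\tau_* .
$$
So $\|a\|_{h^s}\le B/2$ if $C_1$ is large. Since $A\le1$, we have $\omega\ge B^{2\gamma+10}$. For
large $C_1$, Lemma \ref{lem:nf} therefore gives $c$ that satisfies \eqref{hyp} and
$\|c-a\|_{h^s}\le1$. By \eqref{growth},
$$
\|a(\tau_*)\|_{\dot h^s}\ge2RE_0-1\ge RE_0,
$$
which is a contradiction. Thus $\|u(T)\|_{H^s}\ge K$ for some $T\le T_1$. Taking
$K=\delta T^{1/C}$ in the statement just proved gives \eqref{lower-new}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the:wave}]
We use the following result, \cite[Theorem 1.2]{HPTV}. Let $x$ be the variable in $\R$, and let
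$\widehat G(\xi,n)$ be the Fourier transform on $\R\times\T^2$, normalized as in \cite{HPTV}. Put
$$
\|G\|_S=\|G\|_{H^s}+\|xG\|_{L^2},\qquad
\|G\|_{S^+}=\|G\|_S+\|(1-\partial_x^2)^4G\|_S+\|xG\|_S .
$$
Let $s\ge30$, and let $\|G_0\|_{S^+}$ be small enough. Let $G\in C([0,\infty);H^s)$ be the solution
with data $G_0$ of the system in which $g=\widehat G(\tau,\xi,\cdot)$ satisfies
$i\partial_\tau g=\cR(g)+2\|g\|_{\ell^2}^2g$ for each $\xi$. Then there is a solution $U$ of the
defocusing cubic NLS equation such that
\begin{equation}\label{modscat}
\big\|U(t)-\fe^{it\Delta}G(\pi\log t)\big\|_{H^s}\to0\qquad\mbox{as}\,\,\,t\to\infty .
\end{equation}

Let $c$ solve $i\partial_\tau c=\cR(c)$ with $c(0)=a^0$. By Lemma \ref{lem:set} (iii), $c$ remains
supported in $\Lambda$. It conserves the $\ell^2$-norm, so it is global and satisfies \eqref{hyp}
for large $B$. Put $a^\Theta(\tau)=E_0^{-1}c(E_0^{-2}\tau)$, which solves the same equation. Then
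$$
\|a^\Theta(0)\|_{h^s}=1,\qquad\|a^\Theta(\tau_\Theta)\|_{h^s}\ge c_0\Theta^{1/2},\qquad
\tau_\Theta\triangleq E_0^2\tau_*\le\Theta^{2C_0}.
$$
Take $\Theta_k=16^k$ and a real $\varphi\in C_0^\infty((0,1))$ equal to $1$ on $[\frac13,\frac23]$.
Define
$$
\widehat G_0(\xi,n)=\sum_{k\ge k_0}2^{-k}\varphi(\xi-k)\,a_n^{\Theta_k}(0).
$$
Then $\|G_0\|_{S^+}\lesssim\sum_{k\ge k_0}2^{-k}k^{s+8}$, which is small for large $k_0$. For
$\xi\in k+[\frac13,\frac23]$, uniqueness gives
$|\widehat G(\tau,\xi,n)|=2^{-k}|a_n^{\Theta_k}(4^{-k}\tau)|$. At the time
$\tau_k=4^k\tau_{\Theta_k}\le2^{(2+8C_0)k}$, we therefore have $\|G(\tau_k)\|_{H^s}\gtrsim2^k$.
Since $G$ is continuous, $\tau_k\to\infty$. The theorem follows from \eqref{modscat} with
$t_k=\fe^{\tau_k/\pi}$.
\end{proof}

It remains to prove Proposition \ref{prop:main}.

\section{Analyzing the errors}\label{sec:errors}

Throughout this section, $\Theta$ is large in terms of $s$.

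\subsection{Estimates outside $\Lambda$}

\begin{lemma}\label{lem:leak}
Let $c$ satisfy \eqref{hyp} with $B\ge\Theta^{C_0}$. Suppose that $|c_n(\tau)|\le3$ for
$n\in\Lambda$ and $0\le\tau\le\tau_1$, where $\tau_1\le\tau_*$. Then \eqref{on-Lambda} holds on
$[0,\tau_1]$ with $\|\widetilde F\|_{\ell^\infty}\lesssim r^{-1}$.
\end{lemma}

\begin{proof}
Let $\chi$ be the indicator function of $\Z^2\setminus\Lambda$, and let $Y=\|\chi c\|_{\ell^2}$.
Then $Y(0)=0$. By symmetrization,
\begin{equation}\label{dY}
\partial_\tau Y^2\le\frac12\sum\big|\chi_{n_1}-\chi_{n_2}+\chi_{n_3}-\chi_{n_4}\big|\,
|c_{n_1}c_{n_2}c_{n_3}c_{n_4}|+2B^{-\gamma}Y,
\end{equation}
where the sum runs over the nondegenerate rectangles with consecutive vertices $n_1,\dots,n_4$. We
sort them by the vertices lying outside $\Lambda$.

$\bullet$ No vertex, four vertices, or exactly two adjacent vertices. The coefficient vanishes.

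$\bullet$ Exactly one vertex. There is no such rectangle, by Lemma \ref{lem:set} (iii).

$\bullet$ Exactly two opposite vertices $z,z'$. The other two vertices form a pair as in Lemma
\ref{lem:set} (iv), both for $z$ and for $z'$. The point $z$ and this pair determine $z'$. Using
$|c_zc_{z'}|\le\frac12(|c_z|^2+|c_{z'}|^2)$ and $|c_n|\le3$ on $\Lambda$, we bound the contribution
by $O(Y^2)$.

$\bullet$ Exactly three vertices. By Young's inequality and \eqref{interp}, the contribution is
$$
O\big(\|c\|_{\ell^1}\|\chi c\|_{\ell^1}Y^2\big)=O\big(B^2Y^{1-1/s}\,Y^2\big).
$$

As long as $Y\le B^{1-\gamma}$, we have $B^2Y^{1-1/s}\le1$ by the choice of $\gamma$. Then
\eqref{dY} gives $\partial_\tau Y^2\lesssim Y^2+B^{-2\gamma}$. Since $\tau_1\le1$, Gronwall's
inequality yields $Y\lesssim B^{-\gamma}$. As $B$ is large, a continuity argument shows that this
bound holds on all of $[0,\tau_1]$.

By Young's inequality again,
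$\|\cR(c)-\cR(c\,1_\Lambda)\|_{\ell^2}\lesssim B^2Y\lesssim B^{2-\gamma}$. The lemma follows because
$B\ge r$ and $\gamma>3$.
\end{proof}

\subsection{Estimates on the travelling profile}
For a vector or a matrix, $|\cdot|$ denotes the largest modulus of its entries. For a family
indexed by the layers, we put $\|\eta\|_*=(\sum_j|\eta_j|^2)^{1/2}$. We write
$\mean{\eta_j}=r^{-1}\sum_\mu\eta_{j,\mu}$ for the mean over a layer.

\begin{lemma}\label{lem:stab}
Let $(b,P)$ solve \eqref{chain} on $[0,\sigma_1]\subset[0,\sigma_*]$, with the initial values in
\eqref{data}. Suppose that $f,g$ are continuous and $\|f\|_*+\|g\|_*\le w^{-6}$. Then the errors
$$
\eta_j=b_j-\beta_j\one,\qquad\Pi_j=P_j-p_j\one\otimes\one
$$
satisfy $\|\eta\|_*\le w^{-7/4}$ and $\|\Pi\|_*\le w^{-1}$ on $[0,\sigma_1]$.
\end{lemma}

\begin{proof}
We set $\eta_0=\eta_{J+1}=0$ and $\Pi_1=\Pi_{J+1}=g_1=g_{J+1}=0$. By \eqref{chain} and
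\eqref{prof-eq},
\begin{align}
\dot\eta_j&=\big(p_j\mean{\eta_{j-1}}-p_{j+1}\mean{\eta_{j+1}}\big)\one+S_j,\label{eta}\\
\dot\Pi_j&=-\beta_{j-1}\,\eta_j\otimes\one-\beta_j\,\one\otimes\bar\eta_{j-1}
-\eta_j\otimes\bar\eta_{j-1}+g_j,\label{Pi}
\end{align}
with zero initial values, where
\begin{equation}\label{def-S}
S_j=\beta_{j-1}\Pi_j\one-\beta_{j+1}\Pi_{j+1}^*\one
+\Pi_j\eta_{j-1}-\Pi_{j+1}^*\eta_{j+1}+f_j-\varrho_j\one .
\end{equation}
Let $U$ and $\Sigma$ be the suprema of $\|\eta\|_*$ and $\|S\|_*$ on $[0,\sigma_1]$. By a continuity
argument in $\sigma_1$, we may assume $U\le w^{-7/4}$, provided that we improve this bound.

{\bf Estimate on $\eta$.} By \eqref{eta}, the means $\mean{\eta_j}$ solve a linear system with a
real skew-symmetric matrix and source $\mean{S_j}$. The remainders $\eta_j-\mean{\eta_j}\one$ have
derivative $S_j-\mean{S_j}\one$. Hence
\begin{equation}\label{U-Sigma}
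U\le3\sigma_*\Sigma .
\end{equation}

{\bf Estimate on $\Pi$.} Write $\Pi=\Pi^0+\Pi^1$, where $\Pi^0$ is the time integral of the first
two terms on the right side of \eqref{Pi}. We use \eqref{prof-bd} and
$\sigma_*m^{1/2}w^{-1/2}\le w^{1/2}$ to get
\begin{equation}\label{Pi-est}
\|\Pi^0\|_*\lesssim w^{\frac12}U\le w^{-\frac54},\qquad
\|\Pi^1\|_*\le\sigma_*(U^2+w^{-6})\le2\sigma_*w^{-\frac72}\lesssim w^{-\frac54}.
\end{equation}
The contribution of $\Pi^1$ to the first two terms of \eqref{def-S} is
$O(w^{1/2}\,w^{-7/2})$. The next two terms are $O(w^{-5/4}U)$. Therefore
\begin{equation}\label{S-L}
\|S\|_*\le\|L\|_*+O(w^{-3}),\qquad
L_j\triangleq\beta_{j-1}\Pi^0_j\one-\beta_{j+1}(\Pi^0_{j+1})^*\one .
\end{equation}

{\bf Estimate on $L$.} Here we need the cancellation between the two terms of $L_j$. Let a prime
denote evaluation at the time $\sigma'$, and let unprimed quantities be evaluated at $\sigma$. From
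the definition of $\Pi^0$,
\begin{equation}\label{L}
\begin{aligned}
L_j={}&-\int_0^\sigma\big(\beta_{j-1}\beta'_{j-1}-\beta_{j+1}\beta'_{j+1}\big)\eta_j'\,d\sigma'\\
&-\one\int_0^\sigma\beta_j'\,
\overline{\big(\beta_{j-1}\mean{\eta'_{j-1}}-\beta_{j+1}\mean{\eta'_{j+1}}\big)}\,d\sigma' .
\end{aligned}
\end{equation}
By \eqref{prof-bd}, the kernel in the first integral is $O(mw^{-2})$. So this integral is
$O(mw^{-2}\sigma_*U)$ in the norm $\|\cdot\|_*$.

For the second integral, we take the mean of \eqref{eta} and obtain
$$
\beta_{j-1}\mean{\eta'_{j-1}}-\beta_{j+1}\mean{\eta'_{j+1}}
=\frac{\beta_{j-1}}{p_j'}\big(\partial_{\sigma'}\mean{\eta_j'}-\mean{S_j'}\big)
+\Big(\beta_{j-1}\frac{p'_{j+1}}{p'_j}-\beta_{j+1}\Big)\mean{\eta'_{j+1}} .
$$
The last coefficient is $O(m^{1/2}w^{-3/2})$, so its term again contributes
$O(mw^{-2}\sigma_*U)$. The term containing $\mean{S_j'}$ contributes $O(mw^{-1}\sigma_*\Sigma)$.
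In the remaining term we integrate by parts:
$$
\beta_{j-1}\int_0^\sigma\frac{\beta'_j}{p'_j}\,\partial_{\sigma'}\overline{\mean{\eta'_j}}\,d\sigma'
=\frac{\beta_{j-1}\beta_j}{p_j}\,\overline{\mean{\eta_j}}
-\beta_{j-1}\int_0^\sigma\partial_{\sigma'}\Big(\frac{\beta'_j}{p'_j}\Big)
\overline{\mean{\eta'_j}}\,d\sigma' .
$$
By \eqref{prof-bd}, this is $O(mw^{-1}U+mw^{-2}\sigma_*U)$. We now use $\sigma_*=\Theta w$,
\eqref{U-Sigma} and $m=\Theta^{-3}$ to conclude that
$$
\|L\|_*\lesssim m\Theta w^{-1}U+m\Theta\Sigma\lesssim m\Theta^2\Sigma=\Theta^{-1}\Sigma .
$$

For large $\Theta$, this term is absorbed in \eqref{S-L}, and $\Sigma\lesssim w^{-3}$. By
\eqref{U-Sigma}, $U\lesssim\Theta w^{-2}\le w^{-9/5}$. Thus $U\le\frac12w^{-7/4}$, which closes the
continuity argument. The bound on $\Pi$ follows from \eqref{Pi-est}.
\end{proof}

\section{Bootstrap and proof of Proposition \ref{prop:main}}\label{sec:bootstrap}

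Let $c$ satisfy \eqref{hyp}, and define $b,P,q$ by \eqref{bPq}. Let $\sigma_1\le\sigma_*$ be
maximal such that
\begin{equation}\label{boot}
|b_v|\le3,\qquad|P_e|\le3,\qquad|q_e|\le3\qquad\mbox{on}\,\,\,[0,\sigma_1],
\end{equation}
for all $v$ and $e$. By \eqref{data} and \eqref{prof-bd}, $\sigma_1>0$.

\subsection{The low frequency component}
On $[0,\sigma_1]$ we have $|c_n|\le3$ for $n\in\Lambda$. By Lemma \ref{lem:leak}, the system
\eqref{full} holds with $\|\widetilde F\|_{\ell^\infty}\lesssim r^{-1}$. Its third equation gives
$|\dot q_e|\lesssim r^{-1/2}$, and so
$$
|q_e-1|\lesssim\sigma_*r^{-1/2}.
$$
Hence the first two equations of \eqref{full} have the form \eqref{chain}, with
$$
\|f\|_*+\|g\|_*\lesssim J^{1/2}\sigma_*r^{-1/2}\lesssim w^{-8}.
$$
For large $\Theta$, Lemma \ref{lem:stab} applies and gives
\begin{equation}\label{close}
\|b-\beta\one\|_*\le w^{-7/4},\qquad\|P-p\,\one\otimes\one\|_*\le w^{-1}.
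\end{equation}
Together with \eqref{prof-bd}, these estimates show that the inequalities in \eqref{boot} are
strict on $[0,\sigma_1]$. Therefore $\sigma_1=\sigma_*$.

\subsection{The high frequency component}
At the time $\sigma_*$, the profile $\beta$ is supported in the layers $j\ge2\Theta w$, and
$\|\beta\|_{\ell^2}\sim m^{1/2}$. Since $w^{-7/4}$ is much smaller than $m^{1/2}=\Theta^{-3/2}$,
\eqref{close} gives
$$
\sum_{j\ge2\Theta w}|b_{j,\mu}(\sigma_*)|^2\gtrsim m\qquad\mbox{for each}\,\,\,\mu=1,\dots,r .
$$
By Lemma \ref{lem:set} (ii) and \eqref{E0},
$$
\|c(\tau_*)\|_{\dot h^s}^2\ge\sum_v|x_v|^{2s}|b_v(\sigma_*)|^2
\gtrsim rD^{2s}(\Theta w)^sm\gtrsim\Theta^sE_0^2 .
$$
This is \eqref{growth}, and Proposition \ref{prop:main} is proved. \qed

\end{document}
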